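\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\title{Special Lagrangian submanifolds of unbounded topology\\ in a fixed homology class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\maketitle

\begin{abstract}
We show that the homology class of an embedded special Lagrangian
submanifold of a compact almost Calabi--Yau threefold does not bound its
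topology. For example, the Fermat quintic has K\"ahler forms, arbitrarily
close to a Ricci-flat one, for which a single class contains embedded
special Lagrangian submanifolds of infinitely many diffeomorphism types.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This paper addresses the question whether the special Lagrangian
submanifolds in a given homology class fall into finitely many topological
types. We answer it in the negative for almost Calabi--Yau manifolds of
every dimension at least three. The examples come from two special
Lagrangian submanifolds which meet along a curve.

An \emph{almost Calabi--Yau manifold} $(X,J,\om,\Om)$ is a compact K\"ahler
manifold of complex dimension $m$ with a nowhere vanishing holomorphic
$m$-form $\Om$. A submanifold $N$ of real dimension $m$ is \emph{special
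Lagrangian} if $\om|_N=0$ and $\im\Om|_N=0$. We orient it by $\re\Om$. It is
calibrated for a metric conformal to the K\"ahler metric, so the volume of a
closed $N$ depends only on its homology class \cite{HL,JoyceV}. We write
$d^c\phi=-d\phi\circ J$.

Our main result is the following. Its hypotheses are spelled out in
Section~\ref{ss:setup}.

\begin{theorem}\label{thm:main}
Let $L_0,L_1$ be closed connected embedded special Lagrangian submanifolds of
an almost Calabi--Yau threefold $(X,J,\om,\Om)$. Suppose that near some point
they are real analytic and meet cleanly, but not orthogonally, along an arc.
Then there are arbitrarily $C^\infty$-small functions $\phi:X\to\R$ with the
following property. For infinitely many $k$, the class $[L_0]+[L_1]$ contains
an embedded special Lagrangian submanifold of $(X,J,\om+dd^c\phi,\Om)$
diffeomorphic to
\[
   L_0\,\#\,L_1\,\#\,k\,(S^1\times S^2).
\]
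\end{theorem}

One K\"ahler form serves for all these $k$, and $J$, $\Om$ and the K\"ahler
class are unchanged. The hypotheses hold for two real loci in the Fermat
quintic.

\begin{corollary}\label{cor:quintic}
The Ricci-flat K\"ahler form in the hyperplane class of the Fermat quintic is
a $C^\infty$-limit of cohomologous K\"ahler forms for each of which one class
in $H_3$ contains embedded special Lagrangian submanifolds diffeomorphic to
$\R P^3\#\R P^3\#k(S^1\times S^2)$ for infinitely many $k$.
\end{corollary}

By McLean's theorem \cite{McL,JoyceV}, the moduli space of special Lagrangian
submanifolds has dimension $b_1(N)$ at $N$. So in these examples the moduli
space of one homology class has components of arbitrarily large dimension.
Taking products gives examples in other calibrated geometries.

\begin{corollary}\label{cor:other}
In each of the following settings there is a compact example in which one
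homology class contains closed connected embedded submanifolds with unbounded
first Betti number:
\begin{enumerate}[(a)]
\item special Lagrangian submanifolds of almost Calabi--Yau manifolds of any
given complex dimension $m\geq3$;
\item associative submanifolds for closed $G_2$-structures;
\item coassociative submanifolds for closed $G_2$-structures.
\end{enumerate}
\end{corollary}

\medskip

The model for a bound on topology in terms of homology is Castelnuovo's bound
for the genus of a projective curve. Doan and Walpuski \cite{DW} study the
same question for pseudoholomorphic curves. For special Lagrangian surfaces
such a bound is immediate, because an embedded oriented Lagrangian surface
satisfies $\chi(N)=-[N]\cdot[N]$. Thus the range of dimensions in
Corollary~\ref{cor:other}(a) is optimal. In dimension three the question
arises as soon as one tries to count special Lagrangian submanifolds or to
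compactify their moduli spaces, as in Joyce's programme
\cite{JoyceCount,JoyceV}, which is formulated for almost Calabi--Yau
manifolds. Compactness for integral currents does not decide it, since
topology can be lost at singular points of a limit. We know of no earlier
answer in this setting.

The closest earlier constructions concern area minimizing currents in smooth
Riemannian manifolds. De Lellis, De Philippis and Hirsch \cite{DDH} found
minimizing surfaces of infinite topology with smooth boundary, and Liu
\cite{Liu} found calibrated submanifolds with fractal self-intersection
sets. The idea of using a smooth, nonanalytic ambient structure to make two
calibrated sheets meet infinitely often is taken from these papers. Here we
must achieve this by changing only the K\"ahler potential. We then resolve
finitely many of the intersection points with Lawlor necks \cite{Law}, using
a theorem of Joyce \cite{JoyceV}; related gluing theorems are due to Butscher
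\cite{But}, Y.-I.~Lee \cite{YLee} and D.~Lee \cite{DLee}. The remaining
self-intersections are made transverse by a perturbation supported away from
the two original sheets, and are then resolved as well. Since the two sheets
survive this perturbation, the procedure can be repeated indefinitely.

\medskip

The K\"ahler forms that we produce are special, and the construction depends
on their not being real analytic. Our method does not decide the finiteness
question for Ricci-flat K\"ahler forms or for generic ones. In particular, it
does not contradict the conjectures of \cite{JoyceCount} on rational homology
spheres.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local theory}\label{sec:local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $V$ be a ball about $0$ in $\C^3$, with coordinates $z=x+iy$. Let $\om$
be a K\"ahler form on $V$, and let $\Om$ be a nonzero real multiple of
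$dz_1\wedge dz_2\wedge dz_3$. We consider a second system of holomorphic
coordinates $w=\xi+i\eta$ on $V$, and assume:
\begin{enumerate}[({C}1)]
\item $\{y=0\}$ and $\{\eta=0\}$ are Lagrangian, and
$\om=\sum dx_j\wedge dy_j$ at $0$;
\item on the $x_1$-axis, $w_1$ is real and $w_2=w_3=0$;
\item at $0$ we have $dw_2=e^{-i\theta}dz_2$ and $dw_3=e^{i\theta}dz_3$, where
$0<\theta<\pi/2$.
\end{enumerate}
By (C2) and the identity theorem, $w_2$ and $w_3$ vanish on the complex line
$\Lambda:=\{z_2=z_3=0\}\cap V$. The goal of this section is the following
statement.

\begin{proposition}\label{prop:local}
There are smooth families $v_\eps:\R^3\cap V\to\R^3$ and $\phi_\eps:V\to\R$,
defined for small $\eps\geq0$, supported in fixed compact sets and vanishing
for $\eps=0$, such that the graph $\Gamma_\eps:=\{x+iv_\eps(x)\}$ satisfies:
\begin{enumerate}[(i)]
\item $\im\Om$ vanishes on $\Gamma_\eps$;
\item $\om+dd^c\phi_\eps$ vanishes on $\Gamma_\eps$ and on $\{\eta=0\}$;
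\item for $\eps>0$, the submanifolds $\Gamma_\eps$ and $\{\eta=0\}$ have
infinitely many transverse intersection points of each sign.
\end{enumerate}
\end{proposition}

We first record a large supply of graphs satisfying (i).

\begin{lemma}\label{lem:graph}
For a function $h(x)$ put $v=(\p_2h,-\p_1h,0)$ and $F(x)=x+iv(x)$. Then
$F^*\im\Om=0$.
\end{lemma}

\begin{proof}
We have $\im\det(I+iDv)=\operatorname{tr}Dv-\det Dv$. The trace is
$\p_1\p_2h-\p_2\p_1h=0$, and the last row of $Dv$ is zero.
\end{proof}

For a small $\delta>0$, to be fixed below, set
\[
   r:=\sqrt{x_2^2+x_3^2},\qquad
   Q:=\{|x_1|<2\delta,\ r<2\delta\},\qquad
   Q':=\{|x_1|\leq\delta,\ r\leq\delta\}.
\]
We call $\{r=0\}\subset Q$ the \emph{axis}. Let $\chi(x_2,x_3)$ and
$\tilde\chi(y)$ be cutoff functions which equal $1$ near the origin and are
supported in $\{r<\delta\}$ and $\{|y|<\delta\}$, respectively. Given small
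functions $f,a,b,g$ of $x_1$ supported in $[-\delta,\delta]$, define
\begin{equation}\label{eq:ansatz}
   h:=\chi\cdot\Bigl(fx_2+\tfrac12ax_2^2+bx_2x_3\Bigr),\qquad
   \phi':=\chi\,\tilde\chi\,g\,\eta_2\eta_3.
\end{equation}
With $v$ and $F$ as in Lemma~\ref{lem:graph}, put
\[
   \sigma:=F^*(\om+dd^c\phi').
\]
This is a closed $2$-form on $Q$ supported in $Q'$. Along the axis,
\begin{equation}\label{eq:jet}
   v=(f,0,0),\quad \p_1v=(f',0,0),\quad
   \p_2v=(a,-f',0),\quad \p_3v=(b,0,0).
\end{equation}
In particular, $F$ maps the axis into $\Lambda$.

\begin{lemma}\label{lem:jet}
There is a smooth $\R^3$-valued function $S$ near $0\in\R^3$, independent of
$\delta$ and satisfying $S(x_1,0,0)=0$, such that the choice
$(a,b,g)=S(x_1,f,f')$ makes all coefficients of $\sigma$ vanish along the
axis.
\end{lemma}

\begin{proof}
Since $\eta_2=\eta_3=0$ on $\Lambda$, we have
$dd^c\phi'=g\,dd^c(\eta_2\eta_3)$ along the image of the axis. By
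\eqref{eq:jet}, the value of $\sigma$ at $(x_1,0,0)$ is therefore a smooth
function $E(x_1,f,f',a,b,g)\in\bigwedge^2(\R^3)^*$ of six real variables. By
(C1), $E(x_1,0,\dots,0)=0$.

We compute the derivative of $E$ in $(a,b,g)$ at the origin. On the tangent
space $T_0\R^3$, condition (C3) gives
\[
   d\eta_2=-\sin\theta\,dx_2,\quad d\eta_3=\sin\theta\,dx_3,\quad
   d\xi_2=\cos\theta\,dx_2,\quad d\xi_3=\cos\theta\,dx_3.
\]
As $d^c\eta_j=-d\xi_j$, the restriction of $dd^c(\eta_2\eta_3)$ to this space
is
\[
   -d\eta_2\wedge d\xi_3-d\eta_3\wedge d\xi_2=\sin2\theta\;dx_2\wedge dx_3.
\]
Hence the derivative is
\[
   (a,b,g)\mapsto a\,dx_1\wedge dx_2+b\,dx_1\wedge dx_3
   +g\sin2\theta\,dx_2\wedge dx_3.
\]
It is invertible, and the implicit function theorem provides $S$.
\end{proof}

We now make our choices. Because $\eta_2\circ F$ and $\eta_3\circ F$ vanish
on the axis,
\begin{equation}\label{eq:A}
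   \begin{pmatrix}\eta_2\circ F\\ \eta_3\circ F\end{pmatrix}
   =A\begin{pmatrix}x_2\\x_3\end{pmatrix},\qquad
   A(x):=\int_0^1\frac{\p(\eta_2\circ F,\eta_3\circ F)}{\p(x_2,x_3)}
   (x_1,sx_2,sx_3)\,ds.
\end{equation}
For $v=0$ we have $A(0)=\operatorname{diag}(-\sin\theta,\sin\theta)$. Fix
$\delta$ so small that $\bar Q\times\{|y|\leq\delta\}\subset V$, that $S$ is
defined near $[-2\delta,2\delta]\times\{(0,0)\}$, and that for $v=0$ the
matrix $A$ is invertible on $\bar Q$. Then $A$ remains invertible for all
$C^1$-small $v$.

Let $\kappa$ be an even cutoff function supported in $(-\delta,\delta)$ and
equal to $1$ near $0$, and set
\[
   f_0(x_1):=\kappa(x_1)\,e^{-1/x_1^2}\sin(1/x_1),\qquad f_0(0):=0.
\]
This smooth function has integral zero, and it has infinitely many zeroes
with $f_0'>0$ and infinitely many with $f_0'<0$. Write
$\om|_\Lambda=\mu(x_1,y_1)\,dx_1\wedge dy_1$ with $\mu>0$. For small $\eps$,
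define $f$ by
\begin{equation}\label{eq:f}
   \int_0^{f(x_1)}\mu(x_1,s)\,ds=\eps f_0(x_1),
\end{equation}
and define $a,b,g$ by Lemma~\ref{lem:jet}. These four functions are supported
in $[-\delta,\delta]$, depend smoothly on $\eps$, and vanish for $\eps=0$.

\begin{lemma}\label{lem:primitive}
There is a $1$-form $\beta$ supported in $Q'$, with coefficients $O(r^2)$,
such that $d\beta=\sigma$. It depends smoothly on $\eps$ and vanishes for
$\eps=0$.
\end{lemma}

\begin{proof}
We interpolate between two primitives. Let $\rho_s(x)=(x_1,sx_2,sx_3)$ and
$R=x_2\p_2+x_3\p_3$. Since $\rho_0^*\sigma=0$, the form
\[
   \beta_0:=\int_0^1s^{-1}\rho_s^*(i_R\sigma)\,ds
\]
satisfies $d\beta_0=\sigma$. Its coefficients are $O(r^2)$ by
Lemma~\ref{lem:jet}, and it vanishes for $|x_1|\geq\delta$. With
$F_s(x)=x+isv(x)$, the form
\[
   \beta_1:=\int_0^1\om_{F_s(x)}\bigl(iv(x),dF_s(\cdot)\bigr)\,ds+F^*d^c\phi'
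\]
also satisfies $d\beta_1=\sigma$, and it is supported in $Q'$.

Thus $\beta_1-\beta_0=du$ on $Q$, where we normalize $u=0$ for
$x_1\leq-\delta$. Along the axis, $\beta_0$ and $F^*d^c\phi'$ vanish, so
\eqref{eq:jet} and \eqref{eq:f} give
\[
   \p_1u=-\int_0^1f\,\mu(x_1,sf)\,ds=-\eps f_0.
\]
Since $f_0$ has integral zero, $u$ also vanishes for $x_1\geq\delta$. Now
$\beta:=\beta_1-d(\chi u)$ is supported in $Q'$ and equals $\beta_0$ near the
axis. The formulae show the stated dependence on $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take $v_\eps=v$. Then (i) holds by Lemma~\ref{lem:graph}.

The functions $\nu_j:=y_j-v_j(x)$ vanish on $\Gamma_\eps$. The forms
$F^*d^c\nu_j$ equal $-dx_j$ for $\eps=0$, so they form a coframe for small
$\eps$. Write $-\beta=\sum_jc_jF^*d^c\nu_j$. The $c_j$ are $O(r^2)$, hence are
combinations of $x_2^2$, $x_2x_3$, $x_3^2$ with smooth coefficients, by
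Taylor's formula. Inverting \eqref{eq:A}, we obtain
\[
   c_j=\sum_{k,l\in\{2,3\}}c_{jkl}\cdot(\eta_k\eta_l)\circ F.
\]
Multiplying by a fixed cutoff function equal to $1$ on $Q'$, we may assume
that the $c_{jkl}$ have compact support in $Q$. They depend smoothly on
$\eps$ and vanish for $\eps=0$. Set
\[
   \phi'':=\tilde\chi(y)\sum_{j,k,l}c_{jkl}(x)\,\nu_j\,\eta_k\eta_l,\qquad
   \phi_\eps:=\phi'+\phi''.
\]
Since $\nu_j\circ F=0$, we have $F^*d^c\phi''=-\beta$, and therefore
\[
   F^*(\om+dd^c\phi_\eps)=\sigma-d\beta=0.
\]
Every term of $\phi_\eps$ contains a factor $\eta_k\eta_l$. So $d^c\phi_\eps$
vanishes at all points of $\{\eta=0\}$, and this submanifold remains
Lagrangian. This proves (ii).

For (iii), let $\eps>0$ and let $x_1$ be a simple zero of $f_0$. By
\eqref{eq:f}, $f(x_1)=0$ and $f'(x_1)$ has the sign of $f_0'(x_1)$. The point
$(x_1,0,0)$ then lies on both submanifolds. By \eqref{eq:jet} and
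\eqref{eq:A}, the derivative of $\eta\circ F$ at this point is
\[
   \begin{pmatrix}f'\cdot\p w_1/\p z_1&*\\0&A\end{pmatrix}.
\]
Along the axis, $\p w_1/\p z_1$ is real and nonzero by (C2), and
$\det A\neq0$. So the intersection is transverse, and up to a sign
independent of $x_1$ its sign is that of $f_0'(x_1)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global theory}\label{sec:global}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Setup}\label{ss:setup}

Let $(X,J,\om,\Om)$ be an almost Calabi--Yau threefold with K\"ahler metric
$g_\om$. Define $\psi:X\to(0,\infty)$ as the absolute value of $\Om$ on a
unitary frame. Then special Lagrangian submanifolds are calibrated by
$\re\Om$, and hence minimal, for the metric $\psi^2g_\om$.

Given Lagrangian planes $\Pi_0,\Pi_1\subset T_pX$, there are an orthonormal
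basis $e_1,e_2,e_3$ of $\Pi_0$ and \emph{characteristic angles}
$\theta_j\in[0,\pi)$ such that the vectors $e^{i\theta_j}e_j$ span $\Pi_1$.
If both planes are special Lagrangian, then $\sum\theta_j\in\pi\Z$. If they
are moreover transverse, then $\sum\theta_j=\tau\pi$ with $\tau\in\{1,2\}$,
and $\tau$ is called the \emph{type} of $(\Pi_0,\Pi_1)$. Exchanging the planes
exchanges the two types. If $(e_j)$ is a positive basis of $\Pi_0$, then
$(e^{i\theta_j}e_j)$ is a positive basis of $\Pi_1$ exactly when $\tau$ is
even. Since all $\sin\theta_j$ are positive, \emph{the two types correspond
to the two intersection signs}.

The hypotheses of Theorem~\ref{thm:main} are the following.
\begin{enumerate}
\item[(L)] $L_0,L_1\subset X$ are closed connected embedded special
Lagrangian submanifolds.
\item[(K)] There are an open arc $K\subset L_0\cap L_1$ and a point $p\in K$
such that $L_0$, $L_1$ and $K$ are real analytic near $p$, and the
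characteristic angles of $(T_pL_0,T_pL_1)$ are $(0,\theta,\pi-\theta)$ with
$0<\theta<\pi/2$.
\end{enumerate}
Any two special Lagrangian planes meeting in a line have angles of this form
with $0<\theta\leq\pi/2$, so only the orthogonal case is excluded. Nothing is
assumed about $L_0\cap L_1$ away from $p$.

\begin{example}[Fermat quintic]\label{ex:quintic}
Let $X=\{Z_1^5+\dots+Z_5^5=0\}\subset\C P^4$. Let $\Om$ be the standard
residue form and $\om$ the Ricci-flat K\"ahler form in the hyperplane class.
Complex conjugation sends $\Om$ to $\bar\Om$ and, by uniqueness of $\om$,
sends $\om$ to $-\om$. So its fixed locus $L_0=X\cap\R P^4$ is special
Lagrangian. Taking fifth powers of the coordinates shows that
$L_0\cong\R P^3$. For $\zeta=e^{2\pi i/5}$, the automorphism
$\operatorname{diag}(\zeta,\zeta^{-1},1,1,1)$ preserves $\Om$ and $\om$. Let
$L_1$ be the image of $L_0$. Both submanifolds are real analytic and contain
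the circle $L_0\cap\{Z_1=Z_2=0\}$. Along this circle the characteristic
angles are $(0,2\pi/5,3\pi/5)$. Hence (L) and (K) hold. These real loci and
their intersections are studied in \cite{BDLR}.
\end{example}

\begin{example}[flat torus]
In $\C^3/\Z[i]^3$, the images of $\R^3$ and $\R\times(1+i)\R\times(1-i)\R$
satisfy (L) and (K) with $\theta=\pi/4$.
\end{example}

\subsection{Breaking up the arc}

\begin{proposition}\label{prop:pair}
Assume (L) and (K). Then there are arbitrarily $C^\infty$-small functions
$\phi$ and embedded submanifolds $L_0'$ isotopic to $L_0$ such that $L_0'$
and $L_1$ are special Lagrangian for $\om+dd^c\phi$ and have infinitely many
transverse intersection points of each type.
\end{proposition}

\begin{proof}
Let $e_1,e_2,e_3$ be an orthonormal basis of $T_pL_0$ such that $e_1$,
$e^{i\theta}e_2$, $e^{-i\theta}e_3$ span $T_pL_1$. Then $e_1$ spans $T_pK$.
Choose real analytic coordinates $x$ on $L_0$ and $\xi$ on $L_1$, centred at
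$p$, which have these bases as coordinate vectors at $p$ and in which $K$ is
the first coordinate axis. Write
$\Om|_{L_0}=\lambda(x)\,dx_1\wedge dx_2\wedge dx_3$. Replacing $x_3$ by
\[
   \lambda(0)^{-1}\int_0^{x_3}\lambda(x_1,x_2,s)\,ds
\]
preserves these properties and makes $\lambda$ constant.

Since $L_0$ and $L_1$ are totally real, $x$ and $\xi$ extend to holomorphic
coordinates $z$ and $w$ on a small ball about $p$, in which $L_0=\{y=0\}$ and
$L_1=\{\eta=0\}$. By the identity theorem,
$\Om=\lambda(0)\,dz_1\wedge dz_2\wedge dz_3$. Conditions (C1)--(C3) hold, so
Proposition~\ref{prop:local} applies. Extend $\phi_\eps$ by zero, and replace
$L_0$ by $\Gamma_\eps$ inside the ball.
\end{proof}

\subsection{Deformations}

In this subsection $\iota:N\to X$ is a special Lagrangian immersion of a
closed connected $3$-manifold. For a vector field $W$ along $\iota$, the
$1$-form $\alpha=\iota^*(i_W\om)$ determines the normal part of $W$, and
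$\iota^*(i_W\im\Om)=-\psi^3*\alpha$. The following is a version of McLean's
deformation theorem \cite{McL}; see also \cite[\S2]{JoyceV}.

\begin{lemma}\label{lem:stable}
For all $C^\infty$-small $\phi$ there is an immersion $\iota_\phi:N\to X$,
special Lagrangian for $\om+dd^c\phi$, which depends continuously on $\phi$
and satisfies $\iota_0=\iota$. On finite dimensional spaces of functions the
dependence is smooth. The derivative at $0$ in the direction $\phi$
corresponds to the form
\begin{equation}\label{eq:linear}
   \alpha=du-\iota^*d^c\phi,\qquad\text{where $u$ solves}\quad
   d(\psi^3*\alpha)=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi_\phi$ be the time one map of the vector field $W_s$ defined by
$i_{W_s}(\om+s\,dd^c\phi)=-d^c\phi$. Then $\Psi_\phi^*(\om+dd^c\phi)=\om$.
Extend $\iota$ to a symplectic immersion $\Theta$ of a neighbourhood of the
zero section in $T^*N$. For every small function $u$, the immersion
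$\Psi_\phi\circ\Theta\circ du$ is Lagrangian for $\om+dd^c\phi$. The map
\[
   u\mapsto(\Psi_\phi\circ\Theta\circ du)^*\im\Om
\]
sends a neighbourhood of $0$ in $C^{2,1/2}(N)/\R$ to the $3$-forms of class
$C^{0,1/2}$ with integral zero. At $\phi=0$ and $u=0$ its derivative is
$u\mapsto\pm d(\psi^3*du)$, which is an isomorphism. The implicit function
theorem and elliptic regularity give $\iota_\phi$. Differentiating in $\phi$
gives \eqref{eq:linear}.
\end{proof}

Next we show that self-intersections can be made transverse by a
perturbation supported far away from them.

\begin{lemma}\label{lem:generic}
Let $U\subset X$ be an open set such that $\iota^{-1}(U)$ is nonempty and
$\iota$ is injective on it. Then there are arbitrarily small
$\phi\in C_c^\infty(U)$ for which the only multiple points of $\iota_\phi$
are finitely many transverse double points.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_n$ be distinct points of $N\setminus\iota^{-1}(U)$. We claim
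that, with $\alpha$ as in \eqref{eq:linear}, the map
\begin{equation}\label{eq:ev}
   C_c^\infty(U)\to\bigoplus_jT_{p_j}^*N,\qquad
   \phi\mapsto(\alpha(p_1),\dots,\alpha(p_n))
\end{equation}
is onto. Put $Du:=d(\psi^3*du)$ and fix an open ball
$B\subset\iota^{-1}(U)$. Every $3$-form $\rho$ with compact support in $B$
and integral zero equals $d(\psi^3*\beta)$ for a $1$-form $\beta$ with compact
support in $B$. As $\iota(N)\cap U$ is an embedded Lagrangian submanifold of
$U$, we have $\beta=\iota^*d^c\phi$ for some $\phi\in C_c^\infty(U)$: it
suffices to prescribe the normal derivative of $\phi$. For this $\phi$ we get
$Du=\rho$, and $\alpha=du$ outside $B$.

Suppose that vectors $v_j\in T_{p_j}N$ annihilate the image of \eqref{eq:ev}.
The distribution $T(u):=\sum_jdu(v_j)$ vanishes on constants, and $D$ is
formally self-adjoint. So $T=DG$ for a distribution $G$, which is smooth away
from the $p_j$. For all $\rho$ as above,
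\[
   \int_NG\rho=T(u)=0.
\]
Hence $G$ is constant on $B$, and we may assume that it vanishes there. The
manifold $N\setminus\{p_1,\dots,p_n\}$ is connected, so by unique
continuation \cite{Aro} the support of $G$ is contained in
$\{p_1,\dots,p_n\}$. If $G$ were nonzero, it would be a combination of
derivatives of Dirac masses, and $DG$ would have order at least two. As $T$
has order at most one, $G=0$ and all $v_j$ vanish. This proves the claim.

For $n=2,3$ let $M_n\subset N^n$ be the set of $n$-tuples of distinct points
with the same image under $\iota$. These sets are compact because $\iota$ is
an immersion, and none of their points has an entry in $\iota^{-1}(U)$. So
there is a finite dimensional subspace $P\subset C_c^\infty(U)$ on which
\eqref{eq:ev} is onto for all tuples in $M_2$ and $M_3$. Then
\[
   P\times N^n\to X^n,\qquad
   (\phi,p_1,\dots,p_n)\mapsto(\iota_\phi(p_1),\dots,\iota_\phi(p_n))
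\]
is a submersion near $\{0\}\times M_n$. For small $\phi$ the maps
$\iota_\phi$ are uniformly locally injective, so their double and triple
points lie near $M_2$ and $M_3$. By Sard's theorem, for almost all small
$\phi\in P$ the double points are transverse, hence finite in number. There
are no triple points, because the diagonal of $X^3$ has codimension
$12>\dim N^3$.
\end{proof}

\subsection{Connected sums}

We use the following special case of Joyce's gluing theorem. At a transverse
double point $q$ of a special Lagrangian immersion, label the two preimages
$q^+,q^-$ so that the ordered pair of tangent planes has type $1$.

\begin{theorem}[{\cite[Theorems 9.5 and 9.7]{JoyceV}}]\label{thm:joyce}
Let $\iota:\Sigma\to X$ be a special Lagrangian immersion of a closed, possibly
disconnected $3$-manifold in an almost Calabi--Yau threefold. Let
$q_1,\dots,q_n$ be some of its transverse double points, and let $N$ be the
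oriented connected sum of $\Sigma$ with itself at the pairs $q_j^\pm$. Suppose
that $N$ is connected, and that each component of $\Sigma$ contains equally
many points $q_j^+$ and $q_j^-$. Then for small $t>0$ there are special
Lagrangian immersions $\iota_t:N\to X$, homologous to $\iota$, which converge
to $\iota$ as currents when $t\to0$. If $\iota$ has no other multiple points,
then the $\iota_t$ are embeddings.
\end{theorem}

Joyce requires weights $A_j>0$ such that, on each component, the sums of
$\psi(q_j)^3A_j$ over the points $q_j^+$ and over the points $q_j^-$ agree.
Under our hypothesis one can take $A_j=\psi(q_j)^{-3}$. The hypothesis is
automatic when $\Sigma$ is connected.

The last lemma locates an open set to which Lemma~\ref{lem:generic} applies.

\begin{lemma}\label{lem:injective}
In Theorem~\ref{thm:joyce}, let $\iota$ be the inclusion of two distinct
connected embedded submanifolds $\Sigma_0,\Sigma_1$. Then for small $t$ there
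is an open set $U\subset X\setminus(\Sigma_0\cup\Sigma_1)$ such that
$\iota_t^{-1}(U)$ is nonempty and $\iota_t$ is injective on it.
\end{lemma}

\begin{proof}
We work in the metric $\psi^2g_\om$. The volume measure of $\iota_t$, counted
with multiplicity, is $\varphi\mapsto\int_N\iota_t^*(\varphi\re\Om)$. It
therefore converges to the volume measure of $\Sigma_0\cup\Sigma_1$.

Pick $q\in\Sigma_0\setminus\Sigma_1$ and a small radius $R$. Then $B(q,R)$
misses $\Sigma_1$, and for small $t$ the volume of $\iota_t$ in $B(q,R)$ is
less than $\frac32\cdot\frac43\pi R^3$. If a point of $B':=B(q,R/100)$ had two
preimages, the monotonicity formula for minimal submanifolds, applied at that
point with radius $0.99R$, would give a larger volume. So $\iota_t$ is
injective on $\iota_t^{-1}(B')$. This set is nonempty for small $t$.

It remains to see that $\iota_t(N)$ meets $U:=B'\setminus\Sigma_0$. Otherwise
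the interior $O$ of $\iota_t^{-1}(\Sigma_0)$ is nonempty. Near a point of
$\bar O$, the immersion is a graph over $\Sigma_0$. Both submanifolds are
minimal, so the graphing function solves a homogeneous linear elliptic system
with scalar principal part. It vanishes on an open set, hence identically by
\cite{Aro}. Thus $O$ is closed, and $\iota_t(N)\subset\Sigma_0$. For small $t$
this contradicts the convergence of the volume measures.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:main} and its corollaries}\label{sec:proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By Proposition~\ref{prop:pair}, Theorem~\ref{thm:main} reduces to the
following statement.

\begin{theorem}\label{thm:residual}
Suppose that $L_0,L_1$ satisfy (L) and have infinitely many transverse
intersection points of each type. Let $\PP$ be the set of
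$\phi\in C^\infty(X)$ which vanish to infinite order along $L_0\cup L_1$ and
satisfy $\om+dd^c\phi>0$. Then for $\phi$ in a dense $G_\delta$ subset of
$\PP$, the class $[L_0]+[L_1]$ contains embedded special Lagrangian
submanifolds for $\om+dd^c\phi$ diffeomorphic to
$L_0\#L_1\#k(S^1\times S^2)$ for infinitely many $k$.
\end{theorem}

\begin{proof}
The set $\PP$ is open in a closed subspace of $C^\infty(X)$, so it is a Baire
space. For $n\geq1$ let $\PP_n$ consist of those $\phi\in\PP$ for which a
submanifold as in the theorem exists with some $k\geq n$. By
Lemma~\ref{lem:stable}, $\PP_n$ is open. It suffices to show that it is
dense.

Fix $\phi_0\in\PP$ and put $\om_0:=\om+dd^c\phi_0$. This form agrees with
$\om$ at all points of $L_0\cup L_1$. Hence $L_0$ and $L_1$ are special
Lagrangian for $\om_0$, and the types of their intersection points are
unchanged.

\textbf{Step 1.} Choose $n$ transverse intersection points of each type. Each
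of $L_0,L_1$ then contains $n$ points $q_j^+$ and $n$ points $q_j^-$. By
Theorem~\ref{thm:joyce}, the class $[L_0]+[L_1]$ contains a special
Lagrangian immersion $\iota$ for $\om_0$ of
\[
   N:=L_0\,\#\,L_1\,\#\,(2n-1)(S^1\times S^2).
\]
By Lemma~\ref{lem:injective} we may assume that there is an open set $U$,
disjoint from $L_0\cup L_1$, such that $\iota^{-1}(U)$ is nonempty and $\iota$
is injective on it.

\textbf{Step 2.} Lemma~\ref{lem:generic} gives an arbitrarily small
$\phi_1\in C_c^\infty(U)$ and an immersion of $N$ close to $\iota$ which is
special Lagrangian for $\om_0+dd^c\phi_1$ and whose only multiple points are
$l\geq0$ transverse double points. Since $U$ misses $L_0\cup L_1$, we have
$\phi_0+\phi_1\in\PP$.

\textbf{Step 3.} As $N$ is connected, Theorem~\ref{thm:joyce} resolves all $l$
double points without changing the K\"ahler form. The result is an embedded
special Lagrangian submanifold in the class $[L_0]+[L_1]$, diffeomorphic to
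\[
   L_0\,\#\,L_1\,\#\,(2n-1+l)(S^1\times S^2).
\]
Thus $\phi_0+\phi_1\in\PP_n$, and $\PP_n$ is dense.
\end{proof}

Corollary~\ref{cor:quintic} follows from Theorem~\ref{thm:main} and
Example~\ref{ex:quintic}.

\begin{proof}[Proof of Corollary~\ref{cor:other}]
Let $(X,J,\om,\Om)$ be the quintic with one of the K\"ahler forms from
Corollary~\ref{cor:quintic}, and let $N_k$ be the corresponding submanifolds.

For (a), take the product of $X$ with the flat torus $(\C/\Z[i])^{m-3}$, and
the submanifolds $N_k\times(\R/\Z)^{m-3}$.

For (b) and (c), note that $(\psi^2\om,\Om)$ and $(\psi^2\om,-i\Om)$ are
$SU(3)$-structures on $X$. Let $s$ be the coordinate on $S^1$. Since
$ds\wedge\om=(\psi^{-2}ds)\wedge(\psi^2\om)$, the closed forms
\[
   ds\wedge\om+\re\Om\qquad\text{and}\qquad ds\wedge\om+\im\Om
\]
are $G_2$-structures on $S^1\times X$, both with metric
$\psi^{-4}ds^2+\psi^2g_\om$. The first restricts to the volume form on
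$\{0\}\times N_k$, so these submanifolds are associative. The second vanishes
on $S^1\times N_k$, so these submanifolds are coassociative.
\end{proof}

\end{document}
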